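\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\done}{\hfill$\square$\medskip}

\title{On the growth of the number of limit cycles\\ of weakly damped polynomial Li\'enard systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:} {\small Let $H(n,m)$ be the largest number of limit cycles that the system $\dot x=y$, $\dot y=-g(x)-\eps f(x)y$, with fixed polynomials $f,g$ of degrees at most $n,m$, can have for all sufficiently small $\eps>0$. Han and Romanovski proved a lower bound of order $m\ln m$ for $H(m,m)$. We show that $H(m,m)$ grows faster than every power of $m$. More precisely, $H(n,m)\ge\mu^{\frac1{12}\sqrt{\ln\mu/\ln\ln\mu}}$ whenever $\mu=\min\{n,m\}$ is large. All the limit cycles bifurcate from one polycycle of the Hamiltonian system.}

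\section{Introduction and main results}

We study the polynomial Li\'enard system
\begin{equation}\label{sys}
\dot x=y,\qquad \dot y=-g(x)-\eps f(x)y
\end{equation}
in the regime of weak damping: the real polynomials $f$ and $g$ are fixed first, and then $\eps$ is taken small. We write $H(n,m)$ for the supremum of the integers $Z$ for which there are $f,g$, with $\deg f\le n$ and $\deg g\le m$, such that \eqref{sys} has at least $Z$ limit cycles for \emph{every} sufficiently small $\eps>0$. This is the order of quantifiers in \cite[Definition 2.1]{HR}. Allowing $f$ or $g$ to vary with $\eps$ can only increase the number.

Blows and Lloyd \cite{BL} obtained $H(n,1)\ge[n/2]$. Llibre, Mereu and Teixeira \cite{LMT} found $[(n+m-1)/2]$ limit cycles by averaging. Han and Romanovski \cite{HR} repeatedly doubled the degrees by a quadratic substitution and proved
\begin{equation}\label{hr}
H(n,m)\ge\Big(\frac{\ln(m+2)}{2\ln2}-\frac13\Big)n-\gamma_m\quad(n\ge m\ge7),\qquad
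\liminf_{m\to\infty}\frac{H(m\pm r,m)}{m\ln m}\ge\frac1{2\ln2},
\end{equation}
where $\gamma_m$ depends only on $m$ and $r\ge 0$ is fixed. Further estimates for Li\'enard systems can be found in \cite{XH,CDKL}. We know of no earlier lower bound for $H(m,m)$ of larger order than $m\ln m$.

The cycles behind \eqref{hr} correspond to zeros of the first order Melnikov function, which is an Abelian integral. This method has a ceiling. Dong, Liu and Sun \cite[Theorem 1.1]{DLS} bound the total number of isolated zeros of an Abelian integral, over all regular ovals, by a polynomial in the degrees. Results for other classes of vector fields, such as the quartic lower bound of Lundberg \cite{Lu} for the general Hilbert number, give no information on $H(n,m)$. The same is true of results for Li\'enard systems whose damping is not small. For example, if $g=x$ then at most $[n/2]$ limit cycles remain in a compact set as $\eps\to0$, while strong damping can produce $n-1$ of them for $n\ge5$ \cite{DH}.

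We prove the following.

\medskip
$(1)$ If $\mu=\min\{n,m\}$ is sufficiently large, then
$$H(n,m)\ge \mu^{\frac1{12}\sqrt{\ln\mu/\ln\ln\mu}}.$$

$(2)$ For every integer $r\ge0$ and every $A>0$,
$$\lim_{m\to\infty}\frac{H(m\pm r,m)}{m^A}=\infty.$$

$(3)$ The bound in $(1)$ is realized with $\deg f=n$, $\deg g=m$ and $g(+\infty)=+\infty$. The limit cycles are nested, have odd multiplicity, and tend to a single polycycle as $\eps\to0$.

\medskip
Thus weak damping does not keep the number of limit cycles polynomial in the degrees, although the number of zeros of the Melnikov function is polynomial. That a polycycle can produce limit cycles not accounted for by the Abelian integral was discovered by Dumortier and Roussarie \cite{DR}.

In Section 2 we take a potential with many quartic maxima of equal height. At energies of order $\eps^4$ the passage near each maximum stays nonlinear as $\eps\to0$. We use this to realize any composition of $N$ maps $\xi\mapsto\beta^{-1}\ln(e^{\beta\xi}+t)$ as a limit of return maps, with degrees linear in $N$. In Section 3 we construct such compositions with many fixed points. Statements $(1)$--$(3)$ are deduced in Section 4.

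Section 3 has several antecedents. Simulating formulas by commutators is an idea of Ben-Or and Cleve \cite{BC}. Reading a parameter digit by digit in an optimization problem goes back to Carstensen \cite{Ca} and to Mulmuley and Shah \cite{MS}. That short formulas in monomials can have superpolynomially many real zeros follows from the recent disproof \cite{tau} of the $\tau$-conjectures of \cite{Ko,KPTT}, and we claim no priority for this phenomenon. We need an explicit rate for all sizes, and give a proof that does not use \cite{tau}.

\section{Preliminary results}

\head{Definition 2.1.} For $\beta>0$ and $t\in\R$ let
$$S_{\beta,t}(\xi)=\beta^{-1}\ln(e^{\beta\xi}+t),$$
defined where $e^{\beta\xi}+t>0$. A \emph{word of length $N$} is a composition $W=S_{\beta_N,t_N}\circ\dots\circ S_{\beta_1,t_1}$. It has \emph{$Z$ sign changes} if there are points $\xi_0<\dots<\xi_Z$ in its domain at which $W(\xi)-\xi$ is nonzero with alternating signs.

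\medskip
The domain of a word is an open interval. Since $S_{\beta,0}$ is the identity, a word can be lengthened at will, and since $S_{\beta,t}^{-1}=S_{\beta,-t}$, the inverse of a word is a word of the same length.

Throughout this section we fix $N\ge1$, $J=2N+1$, $n\ge8J+1$ and $m\ge5J+4$. Put $q(x)=x(x-1)\cdots(x-J)$ and
\begin{equation}\label{fg}
f=q'+q\,(\varphi+\nu x^{n-J-1}),\qquad g=G',\qquad G=-\tfrac12q^4\,(1-\nu q\,x^{m-5J-4}),
\end{equation}
where $\varphi$ is a polynomial of degree less than $7J$ and $\nu$ is small. For $\nu>0$ we have $\deg f=n$, $\deg g=m$ and $g(+\infty)=+\infty$. Near $[0,J]$ we can write $G=-Q^4/2$ with the analytic function $Q=q\,(1-\nu qx^{m-5J-4})^{1/4}$. Its zeros are $0,1,\dots,J$, and
\begin{equation}\label{atzero}
f(i)=Q'(i),\qquad \sgn Q'(i)=(-1)^{i+1}\qquad(0\le i\le J).
\end{equation}
Along an orbit with $y\ne0$, the energy $E=(y^2-Q^4)/2$ satisfies $dE/dx=-\eps fy$. Substituting $E=\sum_{k\ge1}\eps^kE_k$ and $y=\sum_{k\ge0}\eps^ky_k$ leads to the recursion
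\begin{equation}\label{rec}
y_0=Q^2,\qquad E_k'=-fy_{k-1}\ \ (1\le k\le4),\qquad \sum_{l=0}^ky_ly_{k-l}=2E_k\ \ (1\le k\le3).
\end{equation}
For each $i$ we solve \eqref{rec} for $0<|x-i|<1$, requiring $E_1,E_2,E_3$ to vanish at $i$. By \eqref{atzero}, successive integration gives, as $x\to i$,
\begin{equation}\label{lead}
E_1\sim-\frac{Q^3}3,\quad E_2\sim\frac{Q^2}6,\quad E_3\sim-\frac Q9,\qquad
y_1\sim-\frac Q3,\quad y_2\sim\frac19,\quad y_3\sim-\frac2{27Q}.
\end{equation}
In each case the quotient of the two sides is analytic in $(x,\nu,\varphi)$, also at $x=i$. Hence $E_4-\frac2{27}\ln|Q|$ is analytic as well, and we require it to vanish at $i$. Denote these solutions by $E_k^i$ and put
$$\sigma_{ik}=E_k^{i-1}(i-\tfrac12)-E_k^{i}(i-\tfrac12)\qquad(1\le i\le J,\ 1\le k\le4).$$

\head{Lemma 2.1.} {\it There is $\delta_0>0$ such that for all $\sigma_1,\dots,\sigma_J\in(-\delta_0,\delta_0)$ one can choose $\nu>0$ and $\varphi$ with
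\begin{equation}\label{tune}
\sigma_{i1}=\sigma_{i2}=\sigma_{i3}=0,\qquad \sigma_{i4}=\sigma_i\qquad(1\le i\le J).
\end{equation}}

\noindent{\bf Proof.} The $\sigma_{ik}$ are analytic in $(\nu,\varphi)$. At $(\nu,\varphi)=(0,0)$ we have $Q=q$ and $f=q'$. Then \eqref{lead} holds with equality and $E_4^i=\frac2{27}\ln|q|$, so all $\sigma_{ik}$ vanish. By the implicit function theorem it suffices to show that the differential with respect to $\varphi$ at this point is onto $\R^{4J}$.

Let $\delta$ denote the derivative in the direction $\varphi$. Treat $\eps$ as an indeterminate, and put $\mathbf E=\sum_{k=1}^4\eps^kE_k$, $\mathbf y=\sum_{k=0}^3\eps^ky_k$ and $t=\eps/q$. At the base point
$$\mathbf y=q^2\big(1-\tfrac13t+\tfrac19t^2-\tfrac2{27}t^3\big),$$
and differentiation of \eqref{rec} gives
$$(\delta\mathbf E)'+\eps q'\,\delta\mathbf E/\mathbf y\equiv-\eps q\varphi\,\mathbf y\pmod{\eps^5}.$$
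The function $I=1-t+t^2/3$ satisfies $I'\equiv\eps q'I/\mathbf y\pmod{\eps^4}$. As $\delta\mathbf E$ is divisible by $\eps$, it follows that
$$(I\,\delta\mathbf E)'\equiv-\eps q\varphi\,\mathbf yI\equiv-\eps\varphi\big(q^3-\tfrac43\eps q^2+\tfrac79\eps^2q-\tfrac8{27}\eps^3\big)\pmod{\eps^5}.$$
By \eqref{lead} and the normalization of $E_4$, we have $\delta E_k^i=O(|q|^{5-k})$ near $i$. So the coefficients of $\eps,\dots,\eps^4$ in $I\,\delta\mathbf E^i$ vanish at $i$. Integrating from $i-1$ and from $i$, and subtracting, we get
$$I(i-\tfrac12)\sum_{k=1}^4\eps^k\delta\sigma_{ik}\equiv-\eps\int_{i-1}^i\varphi\big(q^3-\tfrac43\eps q^2+\tfrac79\eps^2q-\tfrac8{27}\eps^3\big)dx\pmod{\eps^5}.$$
Thus the $\delta\sigma_{ik}$ are related by an invertible linear map to the numbers $\int_{i-1}^i\varphi q^l\,dx$, $0\le l\le3$.

Suppose these $4J$ functionals are dependent. Then there is a function $\Omega\not\equiv0$, equal on each interval $(i-1,i)$ to a polynomial in $q$ of degree at most $3$, such that $\int_0^J\varphi\,\Omega\,dx=0$ whenever $\deg\varphi<7J$. On each of these intervals $q$ takes every value at most twice, so $\Omega$ either vanishes identically or has at most six zeros there. Hence $\Omega$ has at most $7J-1$ sign changes, and some $\varphi\ne0$ of degree less than $7J$ satisfies $\varphi\,\Omega\ge0$. This is a contradiction. \done

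From now on we assume \eqref{tune}. Then on $(i-1,i)$ we have
\begin{equation}\label{same}
E_k^{i-1}=E_k^i\quad(k\le3),\qquad E_4^{i-1}=E_4^i+\sigma_i.
\end{equation}
In the strip $i-1<x<i$, for $y\ne0$, put $\eps_*=\eps\sgn y$ and
$$K=\eps^{-4}\Big(E-\sum_{k=1}^4\eps_*^kE_k^{i-1}\Big)+\tfrac2{27}\ln\eps .$$
We shall compare \eqref{sys} with the model system
\begin{equation}\label{model}
\dot U=Y,\qquad \dot Y=2U^3-Y,
\end{equation}
which is the case $Q=x$, $f=1$, $\eps=1$ of the same equations. For the model, $K$ becomes
$$K_0=\frac{Y^2-U^4}2+\Big(\frac{U^3}3+\frac U9\Big)\sgn Y-\frac{U^2}6-\frac2{27}\ln|U|.$$

\head{Lemma 2.2.} {\it For every $M>0$ there is $C>0$ such that the following hold for all large $R$.

$(a)$ Let $\eps$ be small, and let $I_R$ be the subinterval of $(i-1,i)$ on which $|Q|\ge R\eps$. An orbit of \eqref{sys} having $y\ne0$ and $|K|\le M$ over one endpoint of $I_R$ is a graph over all of $I_R$, with $y\neq0$. Along this graph $K$ varies by at most $C\ln R/R$.

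$(b)$ The same holds for \eqref{model} and $K_0$ on the half-lines $U\ge R$ and $U\le-R$. Moreover, along any orbit of \eqref{model} that is a graph over a half-line with $Y\ne0$, the function $K_0$ has a finite limit as $|U|\to\infty$, and $|Y|\sim U^2$.}

\medskip
\noindent{\bf Proof.} By \eqref{lead} and \eqref{same}, on the whole interval $(i-1,i)$ we have $y_k=O(|Q|^{2-k})$ and $E_4^{i-1}=\frac2{27}\ln|Q|+O(1)$. Put $y_*=\sum_{k=0}^3\eps_*^ky_k$. There is $R_0\ge3$ such that $y_*\ge Q^2/2$ when $|Q|\ge R_0\eps$. In that region \eqref{rec} gives
\begin{equation}\label{ysq}
y^2-y_*^2=2\eps^4\big(K+E_4^{i-1}-\tfrac2{27}\ln\eps\big)-\sum_{\substack{k,l\le3\\k+l\ge4}}\eps_*^{k+l}y_ky_l
=O\Big(\eps^4\Big(|K|+\ln\frac{|Q|}\eps\Big)\Big).
\end{equation}
Also $dK/dx=-\eps^{-4}\eps_*f\,(|y|-y_*)$. Therefore, as long as $y\ne0$,
\begin{equation}\label{gron}
\Big|\frac{dK}{dx}\Big|\le C_1\frac{\eps}{Q^2}\Big(|K|+\ln\frac{|Q|}\eps\Big).
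\end{equation}
Since $|Q|$ is comparable to the distance to $\{i-1,i\}$, we have
$$\int_{I_R}\eps Q^{-2}\ln(|Q|/\eps)\,dx=O(\ln R/R),$$
uniformly in $\eps$. Gronwall's inequality gives the bound on the variation of $K$. For large $R$, \eqref{ysq} then keeps $y$ away from zero, so the graph extends over $I_R$. This proves $(a)$.

Both \eqref{ysq} and \eqref{gron} hold for the model on $|U|\ge R_0$, and $U^{-2}\ln|U|$ is integrable at infinity. This proves $(b)$. \done

We next describe the model. It is invariant under $(U,Y)\mapsto(-U,-Y)$. Its only singular point is a semi-hyperbolic saddle at the origin. The stable manifold is tangent to $Y=-U$, and on the center manifold $Y=2U^3+\cdots$ the motion is $\dot U=2U^3+\cdots$.

Call each of the four open quadrants an \emph{end}. An orbit \emph{reaches} an end if it contains a graph over a half-line of the $U$-axis lying in that quadrant. The quadrants with $UY>0$ are positively invariant, and those with $UY<0$ are negatively invariant. Hence each quadrant contains one separatrix, along which $U$ is monotone. Since $|dE/dU|=|Y|\le U^2+\sqrt{2|E|}$, the separatrix is bounded over bounded $U$-intervals. As there is no other singular point, it reaches its end.

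The \emph{label} of an orbit at an end which it reaches is the limit of $K_0$ along the orbit minus the limit of $K_0$ along the separatrix in that end. For two orbits reaching the same end we have $(E-\hat E)'=-2(E-\hat E)/(Y+\hat Y)$. So their labels satisfy
$$\eta-\hat\eta=(E-\hat E)\big|_{U=\pm R}\,\exp\Big(-\int_{\pm R}^{\pm\infty}\frac{2\,dU}{Y+\hat Y}\Big).$$
Consequently the label determines the orbit. Moreover, on the line $U=\pm R$, with $R$ large, it is a $C^1$ function of $E$ with positive derivative on a neighborhood of the separatrix.

\head{Lemma 2.3.} {\it There is an increasing homeomorphism $\Phi$ between two neighborhoods of $0$, with $\Phi(0)=0$, that has the following properties. An orbit of \eqref{model} coming from an end with $UY<0$, with small label $\eta\ne0$, goes to an end with $UY>0$, with label $\Phi(\eta)$. If $\eta>0$, then $Y$ keeps its sign and $U$ changes sign. If $\eta<0$, then $U$ keeps its sign and $Y$ changes sign once. Away from $0$ the map $\Phi$ is $C^1$, and for some $\gamma>0$
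\begin{equation}\label{flat}
\frac{\Phi'(\eta)}{\Phi(\eta)}=\frac{\gamma+o(1)}{\eta^3}\qquad(\eta\to0).
\end{equation}}

\noindent{\bf Proof.} By symmetry we may consider the end $U<0<Y$. The orbit passes close to the saddle and then follows an unstable separatrix. If $\eta>0$, it lies above the invariant curve formed by the two upper separatrices. It therefore goes to the end $U,Y>0$, with positive label. If $\eta<0$, it lies between the two separatrices in $U<0$, where $\dot Y<0$ at every zero of $Y$. It therefore goes to the end $U,Y<0$, with negative label.

By the normal form theorem for semi-hyperbolic points \cite[Theorem 2.19]{DLA}, system \eqref{model} is $C^\infty$ orbitally equivalent near the origin to
$$\dot v=v^3(1+\alpha v^2),\qquad \dot z=-z$$
for some $\alpha\in\R$. For this system the passage $v\mapsto z$ from a section $z=z_0$ to the sections $v=\pm v_0$ satisfies $d\ln|z|/dv=v^{-3}(1+\alpha v^2)^{-1}$. The incoming label is a $C^1$ function of $v$, and on each exit section the outgoing label is a $C^1$ function of $z$. These functions vanish at $0$ with nonzero derivative. The chain rule now gives \eqref{flat}. \done

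Integration of \eqref{flat} yields
\begin{equation}\label{small}
|\Phi(\eta)|=\exp\big(-(\gamma/2+o(1))\,\eta^{-2}\big).
\end{equation}

We return to \eqref{sys}. Near the point $(i,0)$ we use the \emph{chart} $U=Q(x)/\eps$, $Y=y/\eps^2$. After division of the vector field by $\eps Q'(x)$, system \eqref{sys} becomes
$$\dot U=Y,\qquad \dot Y=2U^3-\frac{f(x)}{Q'(x)}\,Y .$$
By \eqref{atzero} this converges to \eqref{model} as $\eps\to0$, in $C^1$ on compact sets. The direction of time is preserved for odd $i$ and reversed for even $i$.

Let $\eps\to0$ along a sequence, and choose an orbit arc of \eqref{sys} for each $\eps$. We say that the arcs \emph{have label $\eta$} at an end of $(i,0)$ if, in the chart, they contain points converging to a point of the model orbit with label $\eta$ at that end. By continuous dependence, their continuations then converge to this model orbit along each of its compact arcs. Put
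$$\Phi_i=\Phi\quad(i\text{ odd}),\qquad \Phi_i=\Phi^{-1}\quad(i\text{ even}).$$
By Lemma 2.3, arcs arriving at $(i,0)$ with a label $\eta\ne0$ in the domain of $\Phi_i$ leave with label $\Phi_i(\eta)$. They cross the line $x=i$ if $\eta>0$, and they turn back if $\eta<0$.

\head{Lemma 2.4.} {\it Arcs leaving $(i-1,0)$ to the right with label $\eta$ stay in $y>0$ until they arrive at $(i,0)$, with label $\eta+\sigma_i$. Arcs leaving $(i,0)$ to the left with label $\eta$ stay in $y<0$ until they arrive at $(i-1,0)$, with label $\eta-\sigma_i$.}

\medskip
\noindent{\bf Proof.} By \eqref{lead} and \eqref{same}, the function $K$ of the strip converges to $K_0$ in the chart at $i-1$, and to $K_0-\sigma_i$ in the chart at $i$. The convergence is locally uniform in the open quadrants concerned.

Consider arcs moving to the right, and let $\Lambda$ be the limit of $K_0$ along the model orbit that they follow at $i-1$. For every large $R$, Lemma 2.2$(b)$ shows that they pass $|U|=R$ with $K=\Lambda+O(\ln R/R)+o(1)$. By Lemma 2.2$(a)$ they then reach $|U|=R$ in the chart at $i$, with
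\begin{equation}\label{arrive}
K_0=\Lambda+\sigma_i+O(\ln R/R)+o(1).
\end{equation}
Here $o(1)$ refers to $\eps\to0$ with $R$ fixed.

Fix one large $R$, and pass to a subsequence along which the arrival points converge. By Lemma 2.2$(b)$, the model orbit through the limit point reaches the corresponding end. Applying \eqref{arrive} for all larger $R$, we see that the limit of $K_0$ along this orbit is $\Lambda+\sigma_i$. The signs of $U$ and $Y$ are the same at departure and arrival, so its label is $\eta+\sigma_i$. This determines the orbit, and so the whole sequence converges. The proof for arcs moving to the left is the same. \done

We can now pass from words to limit cycles.

\head{Theorem 2.1.} {\it Suppose that some word of length $N$ has $Z$ sign changes, and let $n\ge16N+9$, $m\ge10N+9$. Then there are polynomials $f,g$ of the form \eqref{fg}, with $\nu>0$, such that for all sufficiently small $\eps>0$ system \eqref{sys} has at least $Z$ nested limit cycles of odd multiplicity. As $\eps\to0$ they tend to the polycycle $\Gamma=\{y^2=Q^4,\ 0\le x\le J\}$. In particular $H(n,m)\ge Z$.}

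\medskip
\noindent{\bf Proof.} The conditions on $n,m$ are those fixed at the start of the section. We consider orbits that leave $(0,0)$, pass above $(1,0),\dots,(J-1,0)$, turn back at $(J,0)$, pass below the same points, and turn back at $(0,0)$. Write $\tau_i(\eta)=\eta+\sigma_i$. By Lemmas 2.3 and 2.4, one such turn acts on labels by
$$P=\big(\Phi_0\circ\tau_1^{-1}\circ\Phi_1\circ\tau_2^{-1}\circ\dots\circ\Phi_{J-1}\circ\tau_J^{-1}\big)\circ\big(\Phi_J\circ\tau_J\circ\dots\circ\Phi_1\circ\tau_1\big).$$
Call $\eta$ \emph{admissible} if $P(\eta)$ is defined and, in its evaluation, $\Phi_0$ and $\Phi_J$ receive negative arguments while all the other $\Phi_i$ receive positive ones.

\emph{Step 1: choice of the $\sigma_i$.} Let $W=S_{\beta_N,t_N}\circ\dots\circ S_{\beta_1,t_1}$ and $\xi_0<\dots<\xi_Z$ be as in Definition 2.1. By \eqref{small} we can fix $a\in(0,\delta_0/2)$ so small that $b=a+\Phi(-a)$ is defined, is positive, and lies in the range of $\Phi$. For small $\omega>0$ put
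$$c_j=(\gamma\omega/\beta_j)^{1/3}\quad(1\le j\le N),\qquad c_0=c_{N+1}=-a,$$
$$\sigma_{2j+1}=c_{j+1}-c_j\quad(0\le j\le N),\qquad \sigma_{2j}=t_j\Phi(c_j)\quad(1\le j\le N).$$
For small $\omega$ all $|\sigma_i|$ are less than $\delta_0$. We claim that the labels $-a+\omega\xi$, $\xi\in[\xi_0,\xi_Z]$, are admissible for small $\omega$, and that
\begin{equation}\label{zoom}
P(-a+\omega\xi)=-a+\omega W(\xi)+o(\omega)\qquad(\omega\to0),
\end{equation}
uniformly in $\xi$.

For $1\le j\le N$ we have $\omega=o(c_j)$, so \eqref{flat} gives $\frac d{d\xi}\ln\Phi(c_j+\omega\xi)\to\beta_j$. Hence $\Phi(c_j+\omega\xi)/\Phi(c_j)\to e^{\beta_j\xi}$ locally uniformly on $\R$. By monotonicity,
$$\Phi^{-1}\circ\tau_{2j}\circ\Phi\,(c_j+\omega\xi)=c_j+\omega S_{\beta_j,t_j}(\xi)+o(\omega)$$
locally uniformly on the domain of $S_{\beta_j,t_j}$, and here $\Phi$ and $\Phi^{-1}$ receive positive arguments. The translation $\tau_{2j+1}$ replaces $c_j$ by $c_{j+1}$. So the argument of $\Phi_J$ is
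$$\eta^*=-a+\omega W(\xi)+o(\omega)<0.$$

Put $\zeta=a+\Phi(\eta^*)$, so that $\zeta\to b$. After $\Phi_J$ and $\tau_J^{-1}$ the label is $\zeta+c_N$. By \eqref{small} we have $\sigma_{2j}=o(\omega)$, and $\Phi$ is $C^1$ near $\Phi^{-1}(b)>0$. Therefore, near $b$, each map $\Phi\circ\tau_{2j}^{-1}\circ\Phi^{-1}$ involves only positive arguments and differs from the identity by $o(\omega)$. It follows that the argument of $\Phi_0$ is
$$\zeta+c_0+o(\omega)=\Phi(\eta^*)+o(\omega)<0 .$$
Since $\Phi'(-a)>0$, the final label is $\eta^*+o(\omega)$. This proves the claim.

Fix $\omega$ so small that $P(\eta)-\eta$ has alternating signs at the points $\eta_l=-a+\omega\xi_l$, $0\le l\le Z$. Then fix $\nu>0$ and $\varphi$ by Lemma 2.1. The polynomials $f$ and $g$ are now determined, independently of $\eps$.

\emph{Step 2: the limit $\eps\to0$.} Fix a large $R$, and let $x_\eps>0$ be the point near $0$ with $Q(x_\eps)=-R\eps$. The half-line $\{x=x_\eps,\ y>0\}$ is transversal to \eqref{sys}. Parametrize the relevant part of it by the label of the model orbit through the same point of the chart at $0$.

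Take any sequence $\eps\to0$ and any initial labels converging to some $\eta\in[\eta_0,\eta_Z]$. By Lemmas 2.3 and 2.4, the orbits eventually follow the itinerary described above, and their first returns to the half-line have labels converging to $P(\eta)$. By compactness, the first return map is defined on $[\eta_0,\eta_Z]$ for all small $\eps$ and converges uniformly to $P$.

Its displacement therefore changes sign on each interval $(\eta_{l-1},\eta_l)$. As a function of $y$ the displacement is analytic, so it has a zero of odd order in each of these intervals. The corresponding limit cycles are distinct, since each meets the half-line once. They all surround $(1,0)$, so they are nested. Along them $E\to0$ and the range of $x$ tends to $[0,J]$, so they tend to $\Gamma$. \done

\section{Estimate of the number of sign changes of a word}

Let $\mathcal E$ be the real linear span of the functions $e^{-\beta\xi}$, $\beta>0$. It is closed under the bracket $[F,\tilde F]=F'\tilde F-F\tilde F'$, because
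\begin{equation}\label{br}
[e^{-\beta\xi},e^{-\tilde\beta\xi}]=(\tilde\beta-\beta)\,e^{-(\beta+\tilde\beta)\xi}.
\end{equation}

\head{Definition 3.1.} A function $F\in\mathcal E$ has \emph{cost at most $N$} if there are an integer $p\ge1$ and a family of words $W_\delta$ of length $N$, with constant $\beta_j$ and with $t_j=t_j(\delta)$ polynomials vanishing at $0$, such that
\begin{equation}\label{cost}
W_\delta(\xi)=\xi+\delta^pF(\xi)+O(\delta^{p+1}).
\end{equation}

Such a family is analytic in $(\xi,\delta)$ near $\R\times\{0\}$, and \eqref{cost} is its Taylor expansion in $\delta$. In particular, the expansion is locally uniform in $\xi$ and may be differentiated.

\head{Lemma 3.1.} {\it Each function $ce^{-\beta\xi}$ has cost at most $1$. If $F,\tilde F$ have costs at most $N,\tilde N$, then every linear combination of them has cost at most $N+\tilde N$, and $[F,\tilde F]$ has cost at most $2(N+\tilde N)$.}

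\medskip
\noindent{\bf Proof.} For the first assertion take $S_{\beta,c\beta\delta}$. Let $W_\delta,\tilde W_\delta$ represent $F,\tilde F$, with exponents $p,\tilde p$. Rescaling $\delta$ and, if necessary, inverting the word multiplies $F$ by any constant. The composition $W_{\delta^{\tilde p}}\circ\tilde W_{\delta^p}$ represents $F+\tilde F$. Finally, Taylor's formula gives
$$W_\delta\circ\tilde W_\delta-\tilde W_\delta\circ W_\delta=\delta^{p+\tilde p}[F,\tilde F]+O(\delta^{p+\tilde p+1}),$$
so $(\tilde W_\delta\circ W_\delta)^{-1}\circ W_\delta\circ\tilde W_\delta$ represents $[F,\tilde F]$. \done

For each $l\ge1$, let $\langle F_1,\dots,F_l\rangle$ be the iterated bracket along a fixed binary tree of depth $\lceil\log_2l\rceil$, with $\langle F_1\rangle=F_1$. It is linear in each argument. By Lemma 3.1, if all the arguments have cost at most $N$, then
\begin{equation}\label{multi}
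\langle F_1,\dots,F_l\rangle\ \text{ has cost at most }\ 2l^2N .
\end{equation}

The function that we construct is a signed generating function for an optimization problem with a real parameter $\lambda$. The optimal solution records $h^2$ digits of $\lambda$. To read a digit from $\lambda$ one must subtract all the earlier digits, which directly would require a recursion of depth $h^2$. We reduce the depth to $2h$ by storing the digits in the Lagrange multipliers of $h$ linear constraints, with $h$ digits in each multiplier.

Fix an integer $h\ge2$, and put
$$d=h^2,\qquad s=2h^{4h}.$$
All congruences below are modulo $h$. We define a forest with $h$ roots $\rho_c$, one for each residue class $c$. Every other vertex has a type, A or B, and an index in $\{1,\dots,d\}$.
\begin{itemize}
\item The root $\rho_c$ has one child of type A and index $j$ for each $j\equiv c$.
\item A vertex of type A and index $j$ has one child of type B and index $i$ for each $i<j$.
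\item A vertex of type B and index $i$ has one child of type A and index $j$ for each $j<i$ with $j\equiv i$.
\end{itemize}
We write $v_j$ for the child of $v$ with index $j$. Along a branch, the indices of consecutive vertices of type A drop by more than $h$. So a branch contains at most $2h$ vertices besides its root. Every vertex has fewer than $d$ children, and the number of non-root vertices is at most $d+d^2+\dots+d^{2h}\le s$.

An \emph{assignment} $u$ gives each non-root vertex $v$ an integer $u_v$ with $0\le u_v<s$, and each root an integer $u_{\rho_c}$ with $0\le u_{\rho_c}<s^2$. It is \emph{balanced} if all the numbers
$$\Delta_c(u)=\sum_{v\text{ of type B, index}\,\equiv\, c}u_v\ -\ u_{\rho_c}$$
vanish. For $\theta>0$ define $\psi(u,\lambda)=\sum_v\psi_v$, where
\begin{align*}
\psi_v&=\theta^{2j}u_v\Big(\lambda-\sum_{i<j}\theta^iu_{v_i}-\tfrac12\theta^ju_v\Big)&&\text{for $v$ of type A and index $j$},\\
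\psi_v&=-u_v\Big(\sum_{j<i,\ j\equiv i}\theta^{3j+1}u_{v_j}+\tfrac12\theta^{3i+1}u_v\Big)&&\text{for $v$ of type B and index $i$},\\
\psi_v&=u_v\sum_{j\equiv c}\theta^{3j+1}u_{v_j}&&\text{for }v=\rho_c.
\end{align*}

For $k=(k_1,\dots,k_d)\in\{0,\dots,s-1\}^d$ put $\lambda_k=\sum_j\theta^jk_j$. Let $u^k$ be the balanced assignment that gives the value $k_j$ to every vertex of index $j$. It exists, because the values required at the roots are at most $s(s-1)$.

\head{Lemma 3.2.} {\it If $\theta$ is sufficiently small, then for every $k$ the assignment $u^k$ is the unique maximizer of $\psi(\cdot,\lambda_k)$ among balanced assignments.}

\medskip
\noindent{\bf Proof.} Put $\pi_c=\sum_{j\equiv c}\theta^{3j+1}k_j$. On balanced assignments $\psi(u,\lambda_k)$ coincides with
$$\tilde\psi(u)=\psi(u,\lambda_k)+\sum_c\pi_c\Delta_c(u).$$
The added sum contributes $\pi_cu_v$ at each vertex of type B with index congruent to $c$, and $-\pi_cu_{\rho_c}$ at the root $\rho_c$. For a vertex $v$ of index $j$ write $e_v=u_v-k_j$, and note that $u_v(k_j-\frac12u_v)=\frac12k_j^2-\frac12e_v^2$. Up to constants independent of $u$, the contributions of the vertices to $\tilde\psi$ are
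\begin{align*}
&-\tfrac12\theta^{3j}e_v^2+e_v\sum_{i>j}\theta^{2j+i}k_i-u_v\sum_{i<j}\theta^{2j+i}e_{v_i}&&\text{(type A, index $j$)},\\
&-\tfrac12\theta^{3i+1}e_v^2+e_v\sum_{j>i,\ j\equiv i}\theta^{3j+1}k_j-u_v\sum_{j<i,\ j\equiv i}\theta^{3j+1}e_{v_j}&&\text{(type B, index $i$)},\\
&\ u_v\sum_{j\equiv c}\theta^{3j+1}e_{v_j}&&(v=\rho_c).
\end{align*}
Group each term containing a factor $e_{v_i}$ or $e_{v_j}$ with the corresponding child. A vertex of type B and index $i$ has a parent of index $j\ge i+1$, so that $2j+i\ge3i+2$. We obtain
$$\tilde\psi(u)-\tilde\psi(u^k)=\sum_{v\text{ non-root}}\theta^{w(v)}\big(-\tfrac12e_v^2+O(\theta)\,e_v\big).$$
Here $w(v)=3j$ for type A and index $j$, and $w(v)=3i+1$ for type B and index $i$. The implied constants depend only on $h$.

Since the $e_v$ are integers, for small $\theta$ each summand with $e_v\ne0$ is negative. A balanced assignment with all $e_v=0$ is $u^k$. \done

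\head{Theorem 3.1.} {\it For every $h\ge2$, with $s=2h^{4h}$, there is a word of length
$$N_h=(2s^2)^h(2h^4s)^{2h+2}$$
having $s^{h^2}-1$ sign changes.}

\medskip
\noindent{\bf Proof.} Fix $\theta<1/s$ as in Lemma 3.2. Then $\lambda_k$ increases with $k$ in the lexicographic order. As $s$ is even, consecutive vectors $k$ have last coordinates of opposite parity.

Each term of $\psi$ involves either one vertex, or a vertex and its parent. Attaching the latter terms to the child, we write
$$\psi(u,\lambda)=\sum_v\big(\alpha_v(u_v,u_{\bar v})+\lambda\,\beta_v(u_v)\big),$$
where $\bar v$ is the parent of $v$, all $\beta_v\ge0$, and $\alpha_v=\beta_v=0$ at the roots. Choose $L>\sum_v\max\beta_v$, and give the vertices distinct numbers $L_v$ from the sequence $L,2L,4L,\dots$. Let $v_*$ be the vertex of index $d$ whose parent is a root.

For $T>0$ and $z=(z_c)\in(0,\infty)^h$ define elements of $\mathcal E$ by
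$$M_v(a,b)=\chi_v(a)\exp\big(T\alpha_v(a,b)-(L_v+\beta_v(a))\,\xi\big).$$
Here $\chi_v(a)=z_c^a$ if $v$ has type B and index congruent to $c$, $\chi_{\rho_c}(a)=z_c^{-a}$, $\chi_{v_*}(a)=(-1)^a$, and $\chi_v(a)=1$ in all other cases. Starting from the leaves, put
$$F_v(b)=\sum_a\big\langle M_v(a,b),F_{w_1}(a),\dots,F_{w_l}(a)\big\rangle,$$
where $w_1,\dots,w_l$ are the children of $v$ and $a$ runs over the allowed values of $u_v$. At a root there is no dependence on $b$. Finally put $F=\langle F_{\rho_1},\dots,F_{\rho_h}\rangle$.

By multilinearity and \eqref{br}, at the point $\xi=-T\lambda$ we have
\begin{equation}\label{expand}
F=e^{T\lambda\sum_vL_v}\sum_uC(u)\,(-1)^{u_{v_*}}\,e^{T\psi(u,\lambda)}\prod_cz_c^{\Delta_c(u)},
\end{equation}
where the sum is over all assignments. The coefficient $C(u)$ does not depend on $T$, $\lambda$ or $z$. It is a product of factors
$$\sum_{v\in X'}\big(L_v+\beta_v(u_v)\big)-\sum_{v\in X}\big(L_v+\beta_v(u_v)\big),$$
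in which $X,X'$ are disjoint nonempty sets of vertices independent of $u$. The sums of $L_v$ over $X$ and over $X'$ differ by at least $L$. Hence $C(u)$ is nonzero, and its sign does not depend on $u$.

Let $F^0\in\mathcal E$ be the constant term of $F$ as a Laurent polynomial in $z$. It is given by \eqref{expand} with the sum restricted to balanced assignments. By Lemma 3.2 we can fix $T$ so large that, for every $k$, the term $u=u^k$ determines the sign of $F^0(-T\lambda_k)$. Then $F^0$ has alternating signs at the $s^d$ points $-T\lambda_k$.

It remains to bound the cost of $F^0$. Every iterated bracket above has at most $d$ arguments. By Lemma 3.1 and \eqref{multi}, each of the at most $2h$ non-root levels multiplies the cost bound by at most $2d^2s$. The root level multiplies it by at most $2d^2s^2$, and the last bracket by at most $2d^2$. So for each $z$ the function $F$ has cost at most $(2d^2s)^{2h+2}$.

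Since $|\Delta_c(u)|<s^2$, Vandermonde interpolation in each variable expresses $F^0$ as a linear combination, with constant coefficients, of the functions $F$ for $z\in\{1,\dots,2s^2-1\}^h$. Hence $F^0$ has cost at most $N_h$. By \eqref{cost}, the corresponding word $W_\delta$ has $s^d-1$ sign changes for small $\delta>0$. \done

\section{Estimate of $H(n,m)$ and $H(m\pm r,m)$}

\noindent{\bf Theorem 4.1.}\ {\it If $\mu=\min\{n,m\}$ is sufficiently large, then
$$H(n,m)\ge\mu^{\frac1{12}\sqrt{\ln\mu/\ln\ln\mu}}.$$
The bound is realized by a system \eqref{sys} with $\deg f=n$, $\deg g=m$ and $g(+\infty)=+\infty$, and by nested limit cycles of odd multiplicity that tend to one polycycle as $\eps\to0$.}

\medskip
\noindent{\bf Proof.} Let $h$ be the largest integer with $16N_h+9\le\mu$. Theorems 2.1 and 3.1 give a system of the stated kind with at least $Z=s^{h^2}-1$ such limit cycles. As $h\to\infty$,
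$$\ln s\sim4h\ln h,\qquad \ln N_h\sim4h\ln s\sim16h^2\ln h\sim\ln N_{h+1}.$$
Thus $\ln\mu\sim16h^2\ln h$ and $\ln\mu/\ln\ln\mu\sim8h^2$. Consequently
$$\frac{\ln Z}{\ln\mu}\sim\frac h4\sim\frac1{8\sqrt2}\sqrt{\frac{\ln\mu}{\ln\ln\mu}} .$$
Since $8\sqrt2<12$, the theorem follows. \done

Taking $n=m\pm r$ gives the following.

\head{Corollary 4.1.} {\it For every integer $r\ge0$ and every $A>0$, we have $H(m\pm r,m)/m^A\to\infty$ as $m\to\infty$.}

\medskip
We do not determine the true order of growth of $H(m,m)$. The construction also needs both degrees to be large, so it does not improve the first estimate in \eqref{hr} when $m$ is fixed and $n\to\infty$.

\begin{thebibliography}{99}\small

\bibitem{BC} M. Ben-Or, R. Cleve, Computing algebraic formulas using a constant number of registers, SIAM J. Comput. 21 (1992), 54--58.

\bibitem{BL} T. R. Blows, N. G. Lloyd, The number of small-amplitude limit cycles of Li\'enard equations, Math. Proc. Cambridge Philos. Soc. 95 (1984), 359--366.

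\bibitem{Ca} P. J. Carstensen, The complexity of some problems in parametric linear and combinatorial programming, Ph.D. thesis, University of Michigan, 1983.

\bibitem{CDKL} H. Chen, D. Dai, V. Kaloshin, Z. Li, Cyclicity of lips and center-focus problem at infinity, arXiv:2608.17773.

\bibitem{DH} P. De Maesschalck, R. Huzak, Slow divergence integrals in classical Li\'enard equations near centers, J. Dynam. Differential Equations 27 (2015), 177--185.

\bibitem{DLS} G. Dong, C. Liu, Y. Sun, A polynomial bound for the zeros of Abelian integrals, arXiv:2612.22725.

\bibitem{DLA} F. Dumortier, J. Llibre, J. C. Art\'es, Qualitative Theory of Planar Differential Systems, Springer, Berlin, 2006.

\bibitem{DR} F. Dumortier, R. Roussarie, Abelian integrals and limit cycles, J. Differential Equations 227 (2006), 116--165.

\bibitem{HR} M. Han, V. G. Romanovski, On the number of limit cycles of polynomial Li\'enard systems, arXiv:1109.6470.

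\bibitem{Ko} P. Koiran, Shallow circuits with high-powered inputs, in: Innovations in Computer Science (ICS 2011), 309--320.

\bibitem{KPTT} P. Koiran, N. Portier, S. Tavenas, S. Thomass\'e, A $\tau$-conjecture for Newton polygons, Found. Comput. Math. 15 (2015), 185--197.

\bibitem{LMT} J. Llibre, A. C. Mereu, M. A. Teixeira, Limit cycles of the generalized polynomial Li\'enard differential equations, Math. Proc. Cambridge Philos. Soc. 148 (2010), 363--383.

\bibitem{Lu} E. Lundberg, A quartic lower bound for the Hilbert number, arXiv:2612.01169.

\bibitem{MS} K. Mulmuley, P. Shah, A lower bound for the shortest path problem, J. Comput. System Sci. 63 (2001), 253--267.

\bibitem{XH} Y. Xiong, M. Han, New lower bounds for the Hilbert number of polynomial systems of Li\'enard type, J. Differential Equations 257 (2014), 2565--2590.

\bibitem{tau} A disproof of the $\tau$-conjecture for Newton polygons, preprint, arXiv:2612.49731.

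\end{thebibliography}

\end{document}
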